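\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Thr}{\Theta_{\mathrm{refl}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Mean-convex neighborhoods from avoidance]{Mean-convex neighborhoods from the avoidance principle}
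\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Bao and Haslhofer that cylindrical and half-cylindrical singularities of free boundary mean curvature flow have mean-convex and canonical neighborhoods. The known proof rests on the Bamler--Lai classification of ancient cylindrical flows. Ours uses neither this classification nor any spectral asymptotics. We compare the flow with its own time translates, thickened by pieces of chords, select a contact with nearly maximal time lag, and exclude it by local avoidance. The argument also applies without boundary, in all dimensions. We include a direct barrier proof of the nonfattening theorem, and so recover well-posedness through these singularities.
\end{abstract}
\maketitle

\section{Introduction}

Ilmanen's mean-convex neighborhood conjecture asserts that, near a singularity modeled on a shrinking cylinder, a mean curvature flow moves in one direction only. By Hershkovits--White \cite{HW}, weak flows are unique as long as all singularities have this property. The conjecture was proved for necks in \cite{CHH,CHHW}, and in general by Bamler--Lai \cite{BL1,BL2}. These proofs start from a fine spectral analysis, classify the ancient flows asymptotic to a cylinder, and read off mean-convexity from the resulting list. Choi--Haslhofer \cite{CH} have since shortened two of the three cases of the classification.

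For hypersurfaces meeting the wall of a container orthogonally, the weak theory is due to Giga and Sato \cite{GS,Sato}, Mizuno--Tonegawa \cite{MT}, Edelen \cite{Edelen} and Bao \cite{Bao}. Bao--Haslhofer \cite{BH} combined it with the Bamler--Lai classification and the rigidity theorem of Colding--Ilmanen--Minicozzi \cite{CIM} to obtain mean-convex neighborhoods and well-posedness in convex domains. Their extension to general domains \cite{BH2} relies on the same two theorems. Uniqueness of half-cylindrical tangent flows was proved by Ghosh \cite{Ghosh}.

The purpose of this paper is to prove the main results of \cite{BH} without the classification and without the rigidity theorem. We replace both by a maximum principle argument of a few pages. Apart from the foundations of Brakke flows and viscosity solutions, we only use the classical fact that smooth mean-convex shrinkers are cylinders.

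\subsection*{Main results}

Let $\Omega\subset\RR^{n+1}$ be a smooth convex domain. Let $M\subset\bar\Omega$ be a smooth compact free boundary hypersurface, dividing $\bar\Omega$ into closed regions $K,K'$ with $K\cap K'=M$. Write $F_t$ for the free boundary level set flow, set $K_t=F_t(K)$ and $K'_t=F_t(K')$, and let $\cK,\cK'$ be the space-time tracks. The \emph{outer flow} $M_t$ and the \emph{inner flow} $M_t'$ are the time slices of $\partial\cK$ and $\partial\cK'$, where boundaries are relative to $\bar\Omega\times\RR$. Statements about the outer flow apply to the inner flow by symmetry.

A point of a flow is \emph{regular} if the flow is smooth in a space-time neighborhood of it, and \emph{singular} otherwise. We use the dilations $\cD_\lambda(x,t)=(\lambda x,\lambda^2t)$, the metric $d((x,t),(y,s))=\max\{|x-y|,|t-s|^{1/2}\}$, and its balls $P(X,r)$.

\begin{definition}[cylindrical and half-cylindrical singularities]\label{def_sing}
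Let $0\le k<n$ and $t_0>0$. The outer flow has a \emph{$k$-cylindrical singularity} at $X_0=(x_0,t_0)$ if, for some $\rho_i\to0$, the flows $\cD_{1/\rho_i}(\cK-X_0)$ converge for $t<0$, locally smoothly and with multiplicity one, to a rotation of
\[
\big\{\RR^k\times\bar B^{n+1-k}(\sqrt{2(n-k)|t|})\big\}_{t<0}.
\]
For $x_0\in\partial\Omega$, the singularity is \emph{half-cylindrical} if the limit is instead half of such a solid cylinder, cut along a hyperplane of symmetry.
\end{definition}

The main theorem is the following \cite[Theorem 1.2]{BH}.

\begin{theorem}[mean-convex neighborhoods]\label{thm_mcn}
Let $X_0=(x_0,t_0)$ be a cylindrical or half-cylindrical singularity of the outer flow. Then there is $\delta>0$ such that
\[
K_{t_2}\cap B(x_0,\delta)\subseteq K_{t_1}\setminus M_{t_1}
\qquad\text{for } t_0-\delta^2<t_1<t_2<t_0+\delta^2 .
\]
\end{theorem}

We also obtain its companion \cite[Theorem 1.3]{BH}. By an \emph{ancient $k$-cylindrical flow} we mean a unit-regular integral Brakke flow in $\RR^{n+1}$ of finite entropy, defined for all $t\in\RR$ but possibly becoming empty, that has a multiplicity-one shrinking $\RR^k\times S^{n-k}$ as a blowdown. Restricting a reflection-symmetric one to a half-space gives a \emph{half-cylindrical} flow.

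\begin{theorem}[canonical neighborhoods]\label{thm_can}
Let $X_0$ and $k$ be as in Definition \ref{def_sing}. Given $\eps>0$, there is $\delta>0$ such that the following holds for all $X\in\partial\cK\cap P(X_0,\delta)$.
\begin{enumerate}[(i)]
\item At a regular point $X$ we have $H(X)\neq0$. After centering at $X$ and rescaling to $|H(X)|=1$, the flow is $\eps$-close in $C^{\lfloor1/\eps\rfloor}$ on $B(0,1/\eps)\times(-1/\eps^2,0]$ to an ancient $k'$-cylindrical or half-cylindrical flow with $k'\le k$.
\item At a singular point $X$, all tangent flows are multiplicity-one shrinking cylinders or half-cylinders with $k'\leq k$ flat directions.
\end{enumerate}
Moreover, the singular set in $P(X_0,\delta)$ has parabolic Hausdorff dimension at most $k$.
\end{theorem}

Both theorems are deduced from the next one. It is a known consequence of the classification in \cite{BL2}, and our main contribution is to prove it directly. We do not recover the classification itself.

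\begin{theorem}[convexity of ancient cylindrical flows]\label{thm_anc}
Let $\{M_t\}$ be the support of an ancient $k$-cylindrical flow.
\begin{enumerate}[(i)]
\item Distinct time slices are disjoint.
\item At every regular point $(x,t)$ we have $H\neq0$, and $M_t$ lies on one side of its tangent plane at $x$.
\item If there is a regular point at time $t$, then there are no singular points at times $\le t$.
\end{enumerate}
\end{theorem}

Finally, let $T_{\mathrm{disc}}$ be the infimum of the positive times at which $M_t$, $M'_t$ and $F_t(M)$ do not all agree. Fattening cannot occur earlier. We give a shorter proof of \cite[Theorem 1.4]{BH}.

\begin{theorem}[nonfattening]\label{thm_nonfat}
Let $0<T\le T_{\mathrm{disc}}$ be finite. Suppose that each singular point $(x,T)$ admits $\delta>0$ such that one of the inclusions
\[
K_{t_2}\cap B(x,\delta)\subseteq K_{t_1}\setminus M_{t_1},\qquad
K'_{t_2}\cap B(x,\delta)\subseteq K'_{t_1}\setminus M'_{t_1}
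\]
holds for all $T-\delta^2<t_1<t_2\le T$. Then $T<T_{\mathrm{disc}}$.
\end{theorem}

Theorems \ref{thm_mcn} and \ref{thm_nonfat} together give:

\begin{corollary}[well-posedness]
The outer, inner and level set flows agree as long as every singularity is cylindrical or half-cylindrical.
\end{corollary}

\subsection*{Outline of the proofs}

Suppose that a flow close to a cylinder visits some point twice, with time lag $\ell^2$. All such lags are small, so we can select one that is nearly maximal in a region much larger than $\ell$. In this region the flow is disjoint from its time translates by slightly more than $\ell^2$. If the flow looks like a cylinder at some earlier time, then at that time it is separated from these translates by a definite distance. Ilmanen's localized avoidance principle carries the separation forward, which contradicts the double visit. Improving monotonicity for large translations to monotonicity for smaller ones is an idea from Caffarelli's work on flat free boundaries \cite{Caf}, and the selection is that of Ekeland \cite{Eke}.

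To ensure that the flow does look like a cylinder at an earlier time, we thicken the later time slice by pieces of its chords. The key observation is that this preserves the avoidance property. The selection then provides exterior balls for the blowdown, which force it to be a cylinder or a plane. The thickening is a finite version of Andrews' noncollapsing quantity \cite{And}. Its analysis borrows his reflection of tangent planes, and is in the spirit of the convex envelope method of Alvarez--Lasry--Lions \cite{ALL}.

The free boundary is handled by doubling limit flows, as in \cite{BH}. For nonfattening we use, as in \cite{HW,BH}, time translates near the singular set and smooth barriers elsewhere. We take their union instead of interpolating, which removes the need for an arrival time function and for a Neumann cutoff.

\section{Convexity of ancient cylindrical flows}

We begin with the standard facts used in this section. A closed set $\cA\subset\RR^{n+1}\times\RR$, with slices $A_t$, is a \emph{weak set flow} if its indicator function is a viscosity subsolution of the level set equation. This means that whenever the restriction to $\cA$ of a smooth function $f$ has a local minimum, at that point
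\begin{equation}\label{eq_wsf}
\partial_tf\le\tr_{\nu^\perp}D^2f\quad\text{for some unit vector $\nu$ with } Df\in\RR\nu .
\end{equation}

Let $\cF$ be the class of unit-regular integral $n$-dimensional Brakke flows in $\RR^{n+1}$, defined for all $t\in\RR$, whose Gaussian area ratios are at most $7/4$. Unit-regular means that points of Gaussian density one are regular. We denote a flow and its space-time support by the same letter. The \emph{regularity scale} $R(X)$ is the supremum of all $r\geq 0$ such that the flow is smooth with $|A|\le1/r$ in $P(X,r)$.

\begin{enumerate}[(F1)]
\item The class $\cF$ is compact under Brakke convergence. Along a convergent sequence, supports converge locally in the Hausdorff sense, the convergence is smooth near regular points of the limit, and regularity scales converge \cite{Ilm,W05}, \cite[Theorem 4.2]{SW}.
\item Every $\cM\in\cF$ is a weak set flow \cite[Section 10]{Ilm}, \cite[Section 5]{AS}. Comparison with spheres gives $\dist(c,M_{t'})^2\ge\dist(c,M_t)^2-2n(t'-t)$ for $t'\ge t$.
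\item Tangent flows and blowdowns (limits of $\cD_\lambda\cM$ as $\lambda\to0$) are \emph{self-similar}, meaning that they shrink homothetically for $t<0$. The Gaussian area of a blowdown bounds all Gaussian area ratios of $\cM$. If a blowdown is empty or a plane, then $\cM$ is empty or a static plane \cite{Hui,W97}.
\item A smooth, connected, properly embedded shrinker with polynomial area growth and $H>0$ is a round cylinder $\RR^k\times S^{n-k}$, $0\le k<n$ \cite{Hui}, \cite[Theorem 10.1]{CM}. The Gaussian areas of these cylinders lie in $(1,1.53)$ and increase strictly with $k$ \cite{Stone}.
\end{enumerate}
In particular, ancient cylindrical flows belong to $\cF$. As an element of $\cF$, a shrinking cylinder consists of its axis at $t=0$ and is empty for $t>0$.

\subsection{Local avoidance and chord hulls}
In this subsection, we draw two consequences from the following form of the maximum principle.

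\begin{lemma}[two-point principle]\label{lem_two}
Let $\cA,\cB$ be weak set flows. Suppose a smooth function $\Psi(x,y,t)$ has a local minimum over $\{x\in A_t,\ y\in B_t\}$ at a point where $D_x\Psi$ and $D_y\Psi$ are nonzero. Then, for all orthonormal bases $(\xi_a)$ of $(D_x\Psi)^\perp$ and $(\eta_a)$ of $(D_y\Psi)^\perp$,
\[
\partial_t\Psi\le\sum_{a=1}^nD^2\Psi\big((\xi_a,\eta_a),(\xi_a,\eta_a)\big).
\]
\end{lemma}

\begin{proof}
The function $1_{\cA}(x,t)+1_{\cB}(y,t)-\Psi$ has a local maximum. Since both indicators are subsolutions, the parabolic theorem on sums \cite[Theorem 8.3]{CIL} applies. For each $\eps>0$ it gives limiting superjets $(b_1,D_x\Psi,Q_1)$ of $1_\cA$ and $(b_2,D_y\Psi,Q_2)$ of $1_\cB$ with $b_1+b_2=\partial_t\Psi$ and $Q_1\oplus Q_2\le D^2\Psi+\eps I$. By \eqref{eq_wsf}, $b_1\le\sum Q_1(\xi_a,\xi_a)$ and $b_2\le\sum Q_2(\eta_a,\eta_a)$. Add these and let $\eps\to0$.
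\end{proof}

The first consequence is a version of Ilmanen's localized avoidance principle, cf.\ \cite[Appendix C]{CCMS}.

\begin{lemma}[local avoidance]\label{lem_avoid}
Let $\psi=1-|x|^2-(2n+1)t$ and $Q=\{t\ge0,\ \psi\ge0\}$, and let $0<\delta\le1/12$. Let $\cA,\cB$ be weak set flows with $\cA\cap\cB\cap Q=\emptyset$. If the inequality $\dist(x,B_t)\ge\delta\psi(x,t)^2$ holds on $\cA\cap Q\cap\{t=0\}$, then it holds on $\cA\cap Q$.
\end{lemma}

\begin{proof}
Let $\beta$ be the infimum of $|x-y|/\psi(x,t)^2$ over $(x,t)\in\cA\cap Q$ and $y\in B_t$, and suppose $\beta<\delta$. By compactness, $|x-y|$ is bounded away from zero. Hence $\beta$ is positive, and is attained at a point with $t>0$ and $\psi>0$. There $\Psi=|x-y|-\beta\psi(x,t)^2$ has a local minimum with value zero.

With $e=(x-y)/|x-y|$ we have $D_y\Psi=-e$ and $D_x\Psi=e+4\beta\psi x$. The angle $\theta$ between $D_x\Psi$ and $e$ is acute, with $\sin\theta\le4\beta\psi$. Choose the bases so that $\xi_1=\cos\theta\,\eta_1+\sin\theta\,e$ and $\xi_a=\eta_a$ for $a\ge2$. Lemma \ref{lem_two} and $1-\cos\theta\le\sin^2\theta$ give
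\[
(4n+2)\beta\psi\le\frac{(1-\cos\theta)^2}{\beta\psi^2}+4n\beta\psi\le256\beta^3\psi^2+4n\beta\psi .
\]
Thus $2\le256\beta^2$, contradicting $\beta<1/12$.
\end{proof}

For a closed set $A\subset\RR^{n+1}$ and $\sigma\ge0$, define the \emph{chord hull}
\[
A^\sigma=\big\{z : z\in[x,y]\text{ and } |z-x|\,|z-y|\le\sigma\text{ for some }x,y\in A\big\}\supseteq A.
\]
For $z=\lambda x+(1-\lambda)y$ with $\lambda\in[0,1]$, and any $c\in\RR^{n+1}$,
\begin{equation}\label{eq_power}
|z-x|\,|z-y|=\lambda|x-c|^2+(1-\lambda)|y-c|^2-|z-c|^2 .
\end{equation}
In particular,
\begin{equation}\label{eq_ball}
\dist(c,A^\sigma)^2\ge\dist(c,A)^2-\sigma .
\end{equation}
Chord hulls are upper semicontinuous: if $\sigma_i\to\sigma$ and all limit points of the sets $A_i$ lie in $A$, then every limit point $z$ of the sets $A_i^{\sigma_i}$ lies in $A^\sigma$. Indeed, either the chords subconverge, or one endpoint escapes to infinity, which forces the other to converge to $z$.

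\begin{proposition}[chord hulls]\label{prop_hull}
If $\{A_t\}$ is a weak set flow, then so is $\{A_t^\sigma\}$.
\end{proposition}

\begin{proof}
Let $g(z,t)=\inf\{s\geq 0: z\in A_t^s\}\in[0,\infty]$. By the preceding remark, $g$ is lower semicontinuous and the infimum is attained when finite. We claim that if a smooth function $\phi$ touches $g$ from below at $(z,t)$, then at that point
\begin{equation}\label{eq_super}
\partial_t\phi\ge\tr_{\nu^\perp}D^2\phi\quad\text{for some unit vector $\nu$ with }D\phi\in\RR\nu .
\end{equation}

If $g(z,t)=0$, this is \eqref{eq_wsf} for $f=-\phi$. Otherwise $g(z,t)=|z-x||z-y|$, where $z=\lambda x+(1-\lambda)y$ with $0<\lambda<1$ and distinct $x,y\in A_t$. Move the origin so that $D\phi(z,t)=-2z$, and set $\Phi=\phi+|\cdot|^2$. Then $D\Phi(z,t)=0$. By \eqref{eq_power}, the function
\[
E=\lambda'|x'|^2+(1-\lambda')|y'|^2-\Phi\big(\lambda'x'+(1-\lambda')y',t'\big),
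\]
restricted to $x',y'\in A_{t'}$, has a local minimum at $(x,y,\lambda,t)$. Varying $\lambda'$ shows that $|x|=|y|=:r>0$. Also $D_{x'}E=2\lambda x$ and $D_{y'}E=2(1-\lambda)y$. For unit vectors $\xi\perp x$, $\eta\perp y$ and $\mu\in\RR$, the second derivative of $E$ in the direction $(\xi,\eta,\mu)$ is
\[
2-D^2\Phi(\zeta,\zeta),\qquad\text{where }\zeta=\lambda\xi+(1-\lambda)\eta+\mu(x-y).
\]
Given orthonormal bases $(\xi_a)$ of $x^\perp$ and $(\eta_a)$ of $y^\perp$ and numbers $\mu_a$, choose a linear function $L$ with $L(\xi_a,\eta_a)=\mu_a$. Substitute $\lambda'=\lambda+L(x'-x,y'-y)$ in $E$ and apply Lemma \ref{lem_two}. This yields
\begin{equation}\label{eq_zeta}
\sum_{a=1}^nD^2\Phi(\zeta_a,\zeta_a)\le\partial_t\phi+2n .
\end{equation}

Rotate so that $x=(p,q)$, $y=(-p,q)$ and $z=(\kappa p,q)$ lie in the $(e_1,e_2)$-plane, where $p>0$ and $\kappa=2\lambda-1$. For $a\ge2$ take $\xi_a=\eta_a=\zeta_a=e_{a+1}$. Take $\xi_1=(-q,p)/r$ and $\eta_1=\pm(-q,-p)/r$. The second coordinate of $\zeta_1$ is $\kappa p/r$ for the upper sign and $p/r$ for the lower sign. Its first coordinate can be prescribed freely by the choice of $\mu_1$.

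Let $\tau=(\tau_1,\tau_2)$ be a unit vector in this plane orthogonal to $z$, with $\tau=e_2$ if $z=0$. Then
\[
|\kappa|p/r\le|\tau_2|\le p/r .
\]
For $z\ne0$ this follows from $|\tau_2|=|\kappa|p/|z|$ and $|\kappa|r\le|z|\le r$, and for $z=0$ from $\kappa=0$ and $p=r$. So we can arrange $\zeta_1=b\tau$ with some $|b|\le1$, and also with some $|b|\ge1$. (If $\tau_2=0$, then $\kappa=0$ and the upper sign allows $b=1$.) Since \eqref{eq_zeta} is affine in $b^2$, it holds with $\zeta_1=\tau$. As $\tau,e_3,\dots,e_{n+1}$ are orthonormal and orthogonal to $D\phi=-2z$, this proves \eqref{eq_super}.

It remains to pass from $g$ to its sublevel set. Let a smooth function $f$, restricted to $\{g\le\sigma\}$, have a local minimum at $Z$. After adding a quartic term we may assume that the minimum is strict. Put $h_j(s)=j^{-1}e^{j(s-\sigma)}$, and let $Z_j$ minimize $f+h_j(g)$ on a small closed ball around $Z$. The minimum $m_j$ is at most $f(Z)+1/j$. Hence $\limsup g(Z_j)\le\sigma$, and so $Z_j\to Z$. The function $\phi=h_j^{-1}(m_j-f)$ touches $g$ from below at $Z_j$. It is a function of $f$ with negative derivative, so \eqref{eq_super} is the inequality \eqref{eq_wsf} for $f$ at $Z_j$. Now let $j\to\infty$.
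\end{proof}

\subsection{Gaps and exterior balls}
In this subsection, we measure how far a flow stays from the chord hulls of its later slices. Fix $\alpha>0$. For $\cM\in\cF$, $X=(x,t)\in\cM$ and $\ell>0$, define the \emph{gap}
\[
G(X,\ell)=\dist\big(x,(M_{t+\ell^2})^{\alpha\ell^2}\big)\in[0,\infty].
\]
We call $(X,\ell)$ a \emph{contact}, of \emph{scale} $\ell$, if $G(X,\ell)=0$. This notion is invariant under translations and parabolic dilations. Shrinking cylinders have no contacts. Writing $G_i$ for the gap of the $i$-th flow in a sequence, semicontinuity of chord hulls gives
\begin{equation}\label{eq_lsc}
G(X,\ell)\le\liminf G_i(X_i,\ell_i)\quad\text{if }\cM^i\to\cM,\ X_i\to X,\ \ell_i\to\ell>0 .
\end{equation}

The infinitesimal counterpart of a gap is an exterior ball. For $\gamma\ge0$, a regular point $(x,t)$ \emph{satisfies $(E_\gamma)$} if there is a unit normal $\nu$ such that, writing the mean curvature vector as $-H\nu$,
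\begin{equation}\tag{$E_\gamma$}
H\ge\gamma\quad\text{and}\quad\alpha\langle y-x,\nu\rangle\le(H-\gamma)|y-x|^2\ \text{ for all }y\in M_t .
\end{equation}

\begin{lemma}[gaps and exterior balls]\label{lem_gap}
Let $\cM^i\to\cM$ in $\cF$, and let $X$ be a regular point of $\cM$.
\begin{enumerate}[(i)]
\item Let $\gamma\ge0$, and let $\mathcal U$ be a neighborhood of $X$. Suppose that for each small $\ell>0$ we have $G_i(\cdot,\ell)>\gamma\ell^2$ on $\cM^i\cap\mathcal U$ for all $i\ge i(\ell)$. Then $X$ satisfies $(E_\gamma)$.
\item Suppose $X$ satisfies $(E_\gamma)$ with $\gamma>0$. If $\cM^i\ni X_i\to X$ and $\ell_i\to0$, then $G_i(X_i,\ell_i)\ge\gamma\ell_i^2/2$ for large $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $X=(0,0)$. Near $X$, the flows are graphs over the tangent plane of functions $u_i$, which converge smoothly to $u$.

(i) Since the gaps are positive, $u_i(0,s-\ell^2)-u_i(0,s)$ does not vanish for $s$ in a fixed interval around $0$. Choose the normal $\nu$ so that this difference is positive for a sequence $\ell\to0$ and, for each such $\ell$, for infinitely many $i$. We consider only these $\ell$ and $i$.

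Given $y\in M_0\setminus\{0\}$, choose $(y_i,t_i)\in\cM^i$ converging to $(y,0)$, and let $x_i=u_i(0,t_i)\nu$. For small $\ell$, the segment
\[
x_i+\lambda(y_i-x_i),\qquad0\le\lambda\le\alpha\ell^2/|y_i-x_i|^2,
\]
lies in the graphical region and in $(M^i_{t_i})^{\alpha\ell^2}$. It starts below the graph of $u_i(\cdot,t_i-\ell^2)$ and keeps distance more than $\gamma\ell^2$ from it. So the whole segment lies at least $\gamma\ell^2$ below this graph. Let $i\to\infty$, and note that $u(\cdot,-\ell^2)=H\ell^2+O(\ell^4)$ at distance $O(\ell^2)$ from the origin. The two endpoints give
\[
\gamma\ell^2\le H\ell^2+O(\ell^4),\qquad
\alpha\ell^2\frac{\langle y,\nu\rangle}{|y|^2}+\gamma\ell^2\le H\ell^2+O(\ell^4).
\]
Divide by $\ell^2$ and let $\ell\to0$.

(ii) Define $r>0$ by $\alpha/(2r)=H-3\gamma/4$. By $(E_\gamma)$ there is $\kappa>0$ with $|y-r\nu|^2\ge r^2+\kappa|y|^2$ on $M_0$. So the origin is the unique point of $M_0$ nearest to $r\nu$, and this minimum is nondegenerate. Write $X_i=(x_i,t_i)$, let $\nu_i\to\nu$ be the normals at $X_i$, and put $c_i=x_i+r\nu_i$. For large $i$ and small $|s|$, the distance $d_i(s)=\dist(c_i,M^i_s)$ is then attained at a unique point, which is close to the origin and depends smoothly on $s$. Thus $d_i(t_i)=r$, and $d_i'(s)\to H$ as $i\to\infty$ and $s\to0$. By \eqref{eq_ball},
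\[
G_i(X_i,\ell_i)\ge\sqrt{d_i(t_i+\ell_i^2)^2-\alpha\ell_i^2}-r=\Big(H-\frac{\alpha}{2r}+o(1)\Big)\ell_i^2 .
\]
The right side equals $(3\gamma/4+o(1))\ell_i^2$.
\end{proof}

\begin{lemma}[shrinkers with exterior balls]\label{lem_shrink}
Let $\cS\in\cF$ be nonempty and self-similar. If all its regular points at time $-1$ satisfy $(E_0)$, then $\cS$ is a multiplicity-one plane or shrinking cylinder.
\end{lemma}

\begin{proof}
Every varifold shrinker satisfies $\int x\,e^{-|x|^2/4}\,d\mu=0$, by testing with constant vector fields. So if it lies in a half-space whose boundary contains the origin, it lies in that boundary. If it is also integral, with Gaussian area in $(0,2)$, then it is a multiplicity-one plane by the constancy theorem. This applies in particular to stationary cones.

Let $\Sigma=S_{-1}$. Its multiplicity is one almost everywhere, so regular points are dense by Allard's theorem. At a regular point $H=\langle x,\nu\rangle/2\le|x|/2$. Hence, by $(E_0)$, the point $x$ lies on the boundary of an open ball of radius $\alpha/(1+|x|)$ that misses $\Sigma$. By density the same holds for every $x\in\Sigma$. Thus all tangent cones of $\Sigma$ lie in half-spaces and are multiplicity-one planes, so $\Sigma$ is smooth. It is connected, since each component has Gaussian area at least one.

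If $H(x)=0$ at some point, then $\langle x,\nu\rangle=0$, and $(E_0)$ gives $\langle y,\nu\rangle\le0$ for all $y\in\Sigma$. So $\Sigma$ is a plane. Otherwise $\Sigma$ is a cylinder by (F4).
\end{proof}

\begin{lemma}[propagation of gaps]\label{lem_prop}
Let $\cN^j\to\cN$ in $\cF$, where some blowdown of $\cN$ is a cylinder. Then there are $\gamma>0$ and a compact set $Q$ such that the following holds for each $\ell\in(0,2]$ and all $j\ge j(\ell)$. If $\cN^j$ has no contact of scale $\ell$ in $Q$, then $G_j(\cdot,\ell)>\gamma\ell^2$ on $\cN^j\cap P(0,1)$.
\end{lemma}

\begin{proof}
At time $-1$ the cylinder satisfies $(E_H)$, where $H>0$ is its mean curvature. Apply Lemma \ref{lem_gap}(ii) along the blowdown sequence. By compactness we find $T\ge4$ and $0<c\le1/48$ such that, with $\rho^2=(4n+2)T$,
\[
G((x,-T),\ell)\ge2c\ell^2\quad\text{for all }x\in N_{-T}\cap\bar B(0,\rho)\text{ and }\ell\in(0,2].
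\]
Fix $\ell$. By \eqref{eq_lsc}, for large $j$ the same holds for $\cN^j$ with $c$ in place of $2c$. Set
\[
Q=\{t\ge-T,\ |x|^2+(2n+1)(t+T)\le\rho^2\}.
\]
By Proposition \ref{prop_hull}, $B_t=(N^j_{t+\ell^2})^{\alpha\ell^2}$ is a weak set flow, and by hypothesis it is disjoint from $\cN^j$ in $Q$. Shift time by $T$, rescale by $1/\rho$, and apply Lemma \ref{lem_avoid} with $\delta=c\ell^2/\rho$. On the image of $P(0,1)$ we have $\psi\ge1/4$. Hence $G_j(\cdot,\ell)\ge c\ell^2/16$ on $\cN^j\cap P(0,1)$, and we can take $\gamma=c/17$.
\end{proof}

\subsection{Proof of the convexity theorem}
The central step is the following selection argument.

\begin{proposition}[no small contacts]\label{prop_main}
Fix $\alpha>0$, and let $\cM^j\in\cF$ converge to a shrinking cylinder. Then there is no sequence of contacts $(Y_j,\lambda_j)$ of $\cM^j$ with $Y_j\to0$ and $\lambda_j\to0$.
\end{proposition}

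\begin{proof}
Suppose there is. Consider all contacts $(X,\ell)$ of $\cM^j$ with $d(X,0)\le1$ and $\ell\le1$, and let $\eps_j^2$ be the supremum of their scales. Since the cylinder has no contacts, \eqref{eq_lsc} gives $\eps_j\to0$. Among these contacts, choose $(X_j,\ell_j)$ maximizing
\[
\ell-\eps_j\,d(X,Y_j).
\]
The maximum exists, because only the compact set of contacts with $\ell\ge\lambda_j$ competes. It is positive, so $d(X_j,Y_j)\le\eps_j$ and $X_j\to0$. The origin is a singular point of the cylinder, so
\[
r_j:=\max\{\ell_j,R(X_j)\}\to0 .
\]
Pass to a subsequence such that $\cN^j=\cD_{1/r_j}(\cM^j-X_j)\to\cN$ and $\hat\ell_j=\ell_j/r_j\to\hat\ell\in[0,1]$. Then $(0,\hat\ell_j)$ is a contact of $\cN^j$. By maximality and the triangle inequality, every contact $(X,\ell)$ of $\cN^j$ with $\max\{d(X,0),\ell\}\le1/(2r_j)$ satisfies
\begin{equation}\label{eq_select}
\ell\le\hat\ell_j+\eps_j\,d(X,0).
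\end{equation}

Let $\cS$ be a blowdown of $\cN$. Along a diagonal subsequence, $\cS=\lim\cD_{\mu_j}\cN^j$ with $\mu_j\to0$ and $\mu_j/r_j\to\infty$. By \eqref{eq_select}, these flows eventually have no contact of any given scale in any given compact set. By Lemma \ref{lem_gap}(i), all regular points of $\cS$ satisfy $(E_0)$. On the other hand, $\cN$ contains the origin and has $R(0)\le1$, so by (F3) the flow $\cS$ is neither empty nor a plane. By Lemma \ref{lem_shrink}, it is a cylinder.

Lemma \ref{lem_prop} and \eqref{eq_select} now give $\gamma>0$ such that, for each $\ell\in(\hat\ell,2]$ and all large $j$,
\begin{equation}\label{eq_final}
G_j(\cdot,\ell)>\gamma\ell^2\quad\text{on }\cN^j\cap P(0,1).
\end{equation}

Suppose $\hat\ell>0$, and take $\ell$ slightly larger than $\hat\ell$. Since $0\in N^j_0$, by (F2) the slice of $\cN^j$ at time $t=\hat\ell_j^2-\ell^2$ contains a point $x$ with $|x|^2\le2n|t|$. Since $(0,\hat\ell_j)$ is a contact, we have $0\in(N^j_{t+\ell^2})^{\alpha\ell^2}$, and so $G_j((x,t),\ell)\le|x|$. With \eqref{eq_final} this yields
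\[
\gamma\ell^2\le\sqrt{2n(\ell^2-\hat\ell^2)},
\]
which fails as $\ell\downarrow\hat\ell$.

Suppose $\hat\ell=0$. Then $r_j=R(X_j)$ for large $j$, so the origin is a regular point of $\cN$. By \eqref{eq_final} and Lemma \ref{lem_gap}(i), it satisfies $(E_\gamma)$. Lemma \ref{lem_gap}(ii) gives $G_j(0,\hat\ell_j)>0$ for large $j$, which is again a contradiction.
\end{proof}

Call $\cM\in\cF$ \emph{convex} if, at every regular point $(x,t)$, the slice $M_t$ lies on one side of its tangent plane. Let $\cC$ be the set of convex flows, including the empty one. It is invariant under translations and dilations, and it is compact by (F1). Convex flows satisfy $(E_0)$. So, by Lemma \ref{lem_shrink} and (F3),
\begin{equation}\label{eq_types}
\text{a convex flow is empty, a static plane, or ancient cylindrical,}
\end{equation}
and its tangent flows at singular points are cylinders.

\begin{proof}[Proof of Theorem \ref{thm_anc}]
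If $\cM$ had a contact for some $\alpha>0$, then rescaling it along the blowdown sequence would contradict Proposition \ref{prop_main}. So there are no contacts, and (i) follows.

Let $X=(x,t)$ be regular. Apply Lemmas \ref{lem_prop} and \ref{lem_gap}(i) to the constant sequence $\cM-X$. For every $\alpha$ we find that $X$ satisfies $(E_\gamma)$ with some $\gamma>0$. Thus $H>0$, which determines $\nu$. Letting $\alpha\to\infty$ gives $\langle y-x,\nu\rangle\le0$ on $M_t$. This is (ii).

Now let $(x,t)$ be singular. Since $\cM$ is convex, a tangent flow at this point is a cylinder, with axis $V$ say. For each unit vector $e\perp V$ there are regular points $(x_i,t_i)\to(x,t)$ with $t_i<t$ and normals $\nu_i\to e$. The half-space $\{y:\langle y-x_i,\nu_i\rangle\le0\}$ contains $M_{t_i}$. By (F2) with $c=x_i+r\nu_i$ and $r\to\infty$, it contains all later slices. Hence $M_{t'}\subset x+V$ for all $t'\ge t$. Since $\dim V<n$, these slices have no regular points. This is (iii).
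\end{proof}

The same proposition also gives the form of the rigidity theorem of \cite{CIM} that we need.

\begin{corollary}[rigidity]\label{cor_rigid}
Every self-similar flow in $\cF$ that is sufficiently close to $\cC$ belongs to $\cC$.
\end{corollary}

\begin{proof}
Let $\cS^j\in\cF$ be nonempty and self-similar, with $\cS^j\to\cS\in\cC$. All these flows contain the origin, so $\cS$ is a plane or a cylinder. If it is a plane, then for large $j$ the origin is a regular point of $\cS^j$, and $\cS^j$ is a plane. If it is a cylinder, fix $\alpha=1$. A contact $((x,t),\ell)$ of $\cS^j$ with $t+\ell^2<0$ can be rescaled to one that is arbitrarily small and arbitrarily close to the origin. By Proposition \ref{prop_main}, there is no such contact for large $j$. Lemmas \ref{lem_gap}(i) and \ref{lem_shrink} then show that $\cS^j\in\cC$.
\end{proof}

\section{Mean-convex and canonical neighborhoods}

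We need the following foundational facts about free boundary Brakke flows.

\begin{enumerate}[(B1)]
\item If $\cH^n(M_{t_*})<\infty$, there is a unit-regular, cyclic, free boundary integral Brakke flow $\{\mu_t\}_{t\ge t_*}$ starting from $\cH^n\llcorner M_{t_*}$ whose support for $t>t_*$ is the outer flow. For $t_*=0$ the initial surface is $M$ \cite[Theorem 1.8, Corollary 5.5]{Bao}.
\item Let $\tilde\mu_t$ be the reflection of $\mu_t$ across $\partial\Omega$, defined near $\partial\Omega$. Let $\Thr(X,r)$ be Edelen's truncated Gaussian area ratio of $\mu_t+\tilde\mu_t$. Then $e^{C\sqrt r}\Thr(X,r)+Cr^2$ is nondecreasing for small $r$, where $C$ depends only on $\Omega$ and local mass bounds. Its limit $\Thr(X)$ as $r\to0$ is upper semicontinuous and is at least one on the support. Tangent flows at $X$, doubled if $X$ is a boundary point, are self-similar with Gaussian area $\Thr(X)$ \cite[Theorems 5.5, 6.4, Lemma 7.2]{Edelen}.
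\item Let $X_i\to X_0$ in $\bar\Omega\times(t_*,\infty)$ and $r_i\to0$. The rescalings by $1/r_i$ about $X_i$ subconverge to a flow in $\RR^{n+1}$ or to a free boundary flow in a half-space, which we double by reflection. The result, called a \emph{limit flow at $X_0$}, is a unit-regular integral Brakke flow. The convergence has the properties in (F1), up to the boundary \cite[Proposition 4.6, Theorems 4.14, 8.1]{Edelen}, \cite[Theorems 1.2, 1.4 and Section 3]{Bao}.
\end{enumerate}
By (B2), the Gaussian area ratios of a limit flow at $X_0$ are at most $\Thr(X_0)$. Throughout this section, $X_0$, $k$ and $\rho_i$ are as in Definition \ref{def_sing}.

\subsection{Structure of limit flows}
In this subsection, we show that all limit flows at $X_0$ are convex. We first arrange multiplicity one by restarting the flow, as in \cite{CHH,BH}.

\begin{lemma}[multiplicity one]
For a suitable $t_*<t_0$, the flow in (B1) has a multiplicity-one shrinking $\RR^k\times S^{n-k}$ as its (doubled) tangent flow at $X_0$ along the scales $\rho_i$.
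\end{lemma}

\begin{proof}
Consider first the flow starting at time $0$. By (B2) it has bounded area ratios, and $\mu_{t-s^2}(B(x,Cs))\ge s^n/C$ for $x\in M_t$, $t$ near $t_0$ and small $s$. A Vitali covering gives $\cH^n(M_t\cap B(x,r))\le Cr^n$ for such $t$ and all $r\le1$.

Now restart at $t_*=t_0-\rho_j^2$. By this area bound and Definition \ref{def_sing}, the ratio $\Thr(X_0,\rho_j)$ of the restarted flow converges to the Gaussian area of the cylinder as $j\to\infty$. Fixing $j$ large, we get $\Thr(X_0)<2$ from (B2). Any doubled tangent flow along the scales $\rho_i$ is supported on the cylinder. By the constancy theorem it has constant integer multiplicity, which must therefore be one.
\end{proof}

We fix this flow from now on. All its limit flows at $X_0$ belong to $\cF$.

\begin{proposition}[convexity of limit flows]\label{prop_limit}
Every limit flow at $X_0$ is convex. Hence it is empty, a static plane, or an ancient $k'$-cylindrical flow with $k'\le k$.
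\end{proposition}

\begin{proof}
Let $m$ be the space-time measure $(\mu_t+\tilde\mu_t)\,dt$ near $X_0$, where we omit $\tilde\mu_t$ if $x_0\in\Omega$. Let $m^{X,r}$ be its parabolic rescaling by $1/r$ about $X$. We identify flows in $\cF$ with their space-time measures. Limit flows are then exactly the weak limits of $m^{X_i,r_i}$ with $X_i\to X_0$ and $r_i\to0$. Fix a metric for weak convergence, and let $\Delta$ denote the distance from $\cC$.

Suppose $m^{X_i,r_i}\to\cN\notin\cC$. By Corollary \ref{cor_rigid}, there is $0<\eps<\Delta(\cN)$ such that all self-similar flows in $\cF$ with $\Delta\le\eps$ are convex. After passing to a subsequence of $(X_i,r_i)$, we may assume $r_i+d(X_i,X_0)=o(\rho_i)$. Let $s_i$ be the largest $s\in[r_i,\rho_i]$ with $\Delta(m^{X_i,s})\ge\eps$. At scales comparable to $\rho_i$ the rescalings converge to the cylinder, so $s_i=o(\rho_i)$.

A subsequential limit $\cN'$ of $m^{X_i,s_i}$ therefore satisfies $\Delta(\cN')\ge\eps$, and $\Delta(\cD_\lambda\cN')\le\eps$ for all $\lambda<1$. By the choice of $\eps$, its blowdowns are convex, so each is empty, a plane or a cylinder. By (F3) and Theorem \ref{thm_anc}, $\cN'$ is convex. This contradicts $\Delta(\cN')\ge\eps$.

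The last assertion follows from \eqref{eq_types}, the bound on Gaussian area ratios, and (F4).
\end{proof}

\subsection{Proof of the neighborhood theorems}
What remains is the usual blowup argument, cf.\ \cite[Section 7]{BL2} and \cite{BH}. Note that $R(X_i)\to0$ whenever $X_i\to X_0$, since $X_0$ is singular.

\begin{proof}[Proof of Theorem \ref{thm_can}]
Suppose (i) fails at regular points $X_i\to X_0$. Let $\cN$ be a limit flow with centers $X_i$ and scales $R(X_i)$. The origin is a regular point of $\cN$, and $\cN$ is not a plane. By Proposition \ref{prop_limit}, it is ancient $k'$-cylindrical with $k'\le k$. By Theorem \ref{thm_anc}, it has $H(0)\ne0$ and no singular points at times $t\le0$. The convergence is thus smooth on compact subsets of $\{t\le0\}$, and $R(X_i)|H(X_i)|$ has a positive limit. So (i) holds for large $i$, a contradiction.

For (ii), let $\cS^i$ be (doubled) tangent flows at singular points $X_i\to X_0$. Their Gaussian areas are at most $\Thr(X_0)+o(1)$, so eventually $\cS^i\in\cF$. By a diagonal argument, their subsequential limits are limit flows at $X_0$, and hence convex. By Corollary \ref{cor_rigid}, $\cS^i$ is a plane or a cylinder for large $i$. Unit-regularity excludes the plane, and (F4) gives $k'\le k$.

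Finally, limits of singular points are singular. So, by (ii), for each singular $X\in P(X_0,\delta)$, each $\eta>0$ and all small $r$, the singular set in $P(X,r)$ lies within $\eta r$ of a $k$-plane in a single time slice. It is thus covered by $C(n)\eta^{-k}$ parabolic balls of radius $2\eta r$. The standard iteration of such coverings \cite{W97} gives the dimension bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_mcn}]
We first claim that, for some $\delta_0>0$, each line $\{x\}\times\RR$ meets $\partial\cK\cap P(X_0,\delta_0)$ at most once. Otherwise there are points $X_i=(x_i,t_i)$ and $(x_i,t_i+\ell_i^2)$ of $\partial\cK$, with $\ell_i>0$, both converging to $X_0$. Take a limit flow $\cN$ with centers $X_i$ and scales $r_i=\max\{\ell_i,R(X_i)\}$, and assume $\ell_i/r_i\to\ell$. This flow contains the origin and is not a plane, so it is ancient cylindrical. If $\ell>0$, then $0\in N_0\cap N_{\ell^2}$, contradicting Theorem \ref{thm_anc}(i). If $\ell=0$, then the origin is regular and $H(0)\ne0$, so smooth convergence excludes a second visit after the rescaled time $(\ell_i/r_i)^2\to0$. This proves the claim.

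Let $\delta=\rho_i<\delta_0$ with $i$ large, and put $B=B(x_0,\delta)\cap\bar\Omega$. By Definition \ref{def_sing}, the set $B\times\{t_0-\delta^2\}$ lies in the interior of $\cK$. On the other hand, $B\times\{t_0+\delta^2\}$ misses $\cK$. Indeed, the rescalings of $\partial\cK$ converge to the shrinking (half-)cylinder, whose exterior in space-time is connected, includes all positive times, and lies outside the limit of the rescalings of $\cK$ at negative times.

Now let $t_0-\delta^2<t_1<t_2<t_0+\delta^2$ and $x\in K_{t_2}\cap B$. The line through $x$ meets $\partial\cK$ at some time in $[t_2,t_0+\delta^2)$. By the claim, it does not meet $\partial\cK$ at any time in $[t_0-\delta^2,t_1]$. Hence $(x,t_1)$ is an interior point of $\cK$, that is, $x\in K_{t_1}\setminus M_{t_1}$.
\end{proof}

\section{Uniqueness through mean-convex singularities}

This section is independent of the previous two, and uses the viscosity theory of \cite{GS,Sato}. There is a continuous solution $v$ of the level set equation
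\[
\Phi[v]:=\partial_tv-\tr_{(Dv)^\perp}D^2v=0,\qquad Dv\cdot\nu_{\partial\Omega}=0,
\]
with $\cK=\{v\ge0\}$, $\cK'=\{v\le0\}$ and $F_t(M)=\{v(\cdot,t)=0\}$. Here $\nu_{\partial\Omega}$ is the outward normal. Call a closed set a \emph{subsolution} if its indicator function is a viscosity subsolution of this problem. This property is local and is preserved by finite unions. It holds for $\cK$, $\cK'$ and their time translates. It also holds for $\{w\ge c\}$ if $w$ is smooth and, along $\{w=c\}$, we have $Dw\ne0$, $\Phi[w]<0$, and $Dw\cdot\nu_{\partial\Omega}<0$ on $\partial\Omega$. By the comparison principle, two subsolutions with bounded boundaries that are disjoint initially remain disjoint.

\begin{proof}[Proof of Theorem \ref{thm_nonfat}]
For $0<t<T$ we have $M_t=M_t'=K_t\cap K_t'$. So the two alternatives in the hypothesis say that, for $t_1<t_2\le T$ close to $T$,
\begin{equation}\label{eq_alt}
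K_{t_2}\cap K'_{t_1}=\emptyset\ \text{ near }x,\qquad\text{or}\qquad K_{t_1}\cap K'_{t_2}=\emptyset\ \text{ near }x .
\end{equation}
They exclude each other at $x\in M_T$, since $x\in K_T\cap K'_T$ and $K_{t_1}\cup K'_{t_1}=\bar\Omega$. The singular set at time $T$ therefore splits into two compact sets. Choose bounded open neighborhoods $W^+,W^-$ of them with disjoint closures, such that the first alternative holds near $\overline{W^+}$ and the second near $\overline{W^-}$. Let $U\Subset W=W^+\cup W^-$ be a smaller open neighborhood of the singular set, and put $Z=\bar\Omega\setminus U$.

\emph{A defining function.} Near $Z\times\{T\}$ the outer flow is smooth. The set $\cK$ lies on exactly one side of it, because $\partial\cK=\partial\cK'$ before time $T$. So near $Z\times\{T\}$ we can write $\cK=\{w\ge0\}$, where $w$ is smooth, $Dw\ne0$ on $\{w=0\}$, and $|w|$ is bounded away from zero outside a bounded set.

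The mean curvature solves a linear parabolic equation with a homogeneous Robin boundary condition \cite{Stahl}. Hence \eqref{eq_alt}, the strong maximum principle and the Hopf lemma give $\mp\partial_tw>0$ on $M_T\cap\overline{W^\pm}\cap Z$. Multiplying $w$ by a positive function of $x$, we arrange that at time $T$
\begin{equation}\label{eq_cross}
\mp\partial_tw>1\ \text{ on }M_T\cap\partial W^\pm,\qquad|\partial_tw|<1\ \text{ on }M_T\cap\partial U .
\end{equation}

Both $\Phi[w]$ and, on $\partial\Omega$, the derivative $Dw\cdot\nu_{\partial\Omega}$ vanish where $w=0$. So they are $O(|w|)$. Multiply $w$ by $e^{-L_1\beta(x)}$, where $L_1$ is large, $D\beta\cdot\nu_{\partial\Omega}=1$ on $\partial\Omega$, and $\sup|\beta|$ is so small that \eqref{eq_cross} persists. Then multiply by $e^{-L_2(t-T)}$ with $L_2$ large, which does not affect \eqref{eq_cross}. Now $Dw\cdot\nu_{\partial\Omega}<0$ and $\Phi[w]<0$ wherever $w$ is small and positive. Thus $\{w\ge c\}$ is a subsolution for all small $c>0$.

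\emph{The barrier.} Fix a small $\tau>0$ and let $I=[T-\tau,T+\tau]$. For $0<c\ll\tau$, set
\[
\cB_c=\bigcup_\pm\big\{(x,t)\in\overline{W^\pm}\times I: x\in K_{t\pm c}\big\}\ \cup\ \big\{(x,t)\in Z\times I: w(x,t)\ge c\big\}.
\]
By \eqref{eq_cross}, near $\partial W^\pm$ the inequality $w(x,t\pm c)\ge0$ implies $w(x,t)\ge c$, and near $\partial U\cap W^\pm$ the reverse implication holds. So wherever one piece is cut off, it is contained in the other. Hence $\cB_c$ is locally a union of subsolutions, and is itself a subsolution.

At time $t=T-\tau$ it is disjoint from $K'_t$, by \eqref{eq_alt} and because $K_t\cap K'_t=M_t$. By comparison, $\cB_c\subset\{v>0\}$.

\emph{Conclusion.} Consider times with $|t-T|<\tau$. Every interior point of $\cK$ lies in $\cB_c$ for small $c$, so $\{v=0\}\subset\partial\cK$. Moreover, every $(x,t)\in\cK$ is a limit of points of $\bigcup_c\cB_c$. For $x\in W^\pm$ take the points $(x,t\mp c)$, and otherwise take nearby points with $w>0$. So $\{v=0\}\subset\partial\cK'$ as well. The opposite inclusions hold since $v$ is continuous. Thus $M_t=M'_t=F_t(M)$ for these times, and $T_{\mathrm{disc}}\ge T+\tau$.
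\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ALL} O. Alvarez, J.-M. Lasry, P.-L. Lions. Convex viscosity solutions and state constraints. \emph{J. Math. Pures Appl.} 76, 1997.
\bibitem{AS} L. Ambrosio, H. M. Soner. Level set approach to mean curvature flow in arbitrary codimension. \emph{J. Differential Geom.} 43, 1996.
\bibitem{And} B. Andrews. Noncollapsing in mean-convex mean curvature flow. \emph{Geom. Topol.} 16, 2012.
\bibitem{BL1} R. Bamler, Y. Lai. The PDE-ODI principle and cylindrical mean curvature flows. arXiv:2512.25050.
\bibitem{BL2} R. Bamler, Y. Lai. Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture. arXiv:2512.24524.
\bibitem{Bao} Y. Bao. Some foundational results for free boundary Brakke flows. arXiv:2606.14021.
\bibitem{BH} Y. Bao, R. Haslhofer. Free boundary flow through cylindrical singularities. arXiv:2606.17353.
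\bibitem{BH2} Y. Bao, R. Haslhofer. Quantitative avoidance for free boundary flows and applications. arXiv:2609.01026.
\bibitem{Caf} L. Caffarelli. A Harnack inequality approach to the regularity of free boundaries II. Flat free boundaries are Lipschitz. \emph{Comm. Pure Appl. Math.} 42, 1989.
\bibitem{CCMS} O. Chodosh, K. Choi, C. Mantoulidis, F. Schulze. Mean curvature flow with generic initial data. \emph{Invent. Math.} 237, 2024.
\bibitem{CH} K. Choi, R. Haslhofer. Ancient cylindrical flows with fast or slow convergence. arXiv:2608.30787.
\bibitem{CHH} K. Choi, R. Haslhofer, O. Hershkovits. Ancient low-entropy flows, mean-convex neighborhoods, and uniqueness. \emph{Acta Math.} 228, 2022.
\bibitem{CHHW} K. Choi, R. Haslhofer, O. Hershkovits, B. White. Ancient asymptotically cylindrical flows and applications. \emph{Invent. Math.} 229, 2022.
\bibitem{CIM} T. Colding, T. Ilmanen, W. Minicozzi. Rigidity of generic singularities of mean curvature flow. \emph{Publ. Math. IH\'ES} 121, 2015.
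\bibitem{CM} T. Colding, W. Minicozzi. Generic mean curvature flow I; generic singularities. \emph{Ann. of Math.} 175, 2012.
\bibitem{CIL} M. Crandall, H. Ishii, P.-L. Lions. User's guide to viscosity solutions of second order partial differential equations. \emph{Bull. Amer. Math. Soc.} 27, 1992.
\bibitem{Edelen} N. Edelen. The free-boundary Brakke flow. \emph{J. Reine Angew. Math.} 758, 2020.
\bibitem{Eke} I. Ekeland. On the variational principle. \emph{J. Math. Anal. Appl.} 47, 1974.
\bibitem{Ghosh} S. Ghosh. Uniqueness of tangent flows in free boundary flow. arXiv:2609.03185.
\bibitem{GS} Y. Giga, M.-H. Sato. Neumann problem for singular degenerate parabolic equations. \emph{Differential Integral Equations} 6, 1993.
\bibitem{HW} O. Hershkovits, B. White. Nonfattening of mean curvature flow at singularities of mean convex type. \emph{Comm. Pure Appl. Math.} 73, 2020.
\bibitem{Hui} G. Huisken. Asymptotic behavior for singularities of the mean curvature flow. \emph{J. Differential Geom.} 31, 1990.
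\bibitem{Ilm} T. Ilmanen. Elliptic regularization and partial regularity for motion by mean curvature. \emph{Mem. Amer. Math. Soc.} 108, 1994.
\bibitem{MT} M. Mizuno, Y. Tonegawa. Convergence of the Allen--Cahn equation with Neumann boundary conditions. \emph{SIAM J. Math. Anal.} 47, 2015.
\bibitem{Sato} M.-H. Sato. Interface evolution with Neumann boundary condition. \emph{Adv. Math. Sci. Appl.} 4, 1994.
\bibitem{SW} F. Schulze, B. White. A local regularity theorem for mean curvature flow with triple edges. \emph{J. Reine Angew. Math.} 758, 2020.
\bibitem{Stahl} A. Stahl. Convergence of solutions to the mean curvature flow with a Neumann boundary condition. \emph{Calc. Var. PDE} 4, 1996.
\bibitem{Stone} A. Stone. A density function and the structure of singularities of the mean curvature flow. \emph{Calc. Var. PDE} 2, 1994.
\bibitem{W97} B. White. Stratification of minimal surfaces, mean curvature flows, and harmonic maps. \emph{J. Reine Angew. Math.} 488, 1997.
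\bibitem{W05} B. White. A local regularity theorem for mean curvature flow. \emph{Ann. of Math.} 161, 2005.
\end{thebibliography}

\end{document}
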